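\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathsf G}
\newcommand{\K}{\mathsf K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\re}{\operatorname{Re}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{Orientable minimal surfaces of index $n+1$ in the $n$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kusner and Wang characterized the Clifford torus as the minimal torus of least Morse index in $S^4$. They conjectured that a closed orientable minimal surface in $S^n$ which is not totally geodesic has index at least $n+2$, with equality only for the Clifford torus. We prove that both assertions fail for every $n\ge6$: there are closed orientable immersed minimal surfaces of arbitrarily large genus in $S^n$ with index $n+1$, the least possible value, and others with index $n+2$.
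\end{abstract}
\maketitle

\section{Introduction}

The conformal vector fields of the unit sphere $S^n$ make every closed minimal surface unstable. This goes back to Simons \cite{Si}, and it shows that the Morse index is at least $n+1$ unless the surface is totally geodesic \cite[Lemma 2.2]{KW}. The Veronese projective plane attains this bound \cite{Kar}. For orientable surfaces one has expected more. In $S^3$, Urbano \cite{Ur} obtained the bound $5$, with equality only for the Clifford torus, and Ejiri \cite{Ej} gave stronger bounds for $2$-spheres in any codimension. Kusner and Wang \cite{KW} proved that minimal tori in $S^4$ have index at least $6$, again with equality only for the Clifford torus. They conjectured \cite[Section 4.2]{KW} that their theorem extends, with the bound $n+2$, to all closed orientable minimal surfaces in $S^n$ which are not totally geodesic.

There has been recent progress for $n=4$. Bernstein and Ketover \cite{BK} proved the conjectured inequality in every genus, and Carlotto, Li and Wang \cite{CLW} characterized the Veronese surface by its index $5$. We determine the least index of an orientable, non-totally geodesic surface for all $n\ge6$, and find that the conjecture is false.

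\begin{theorem}\label{main}
Let $n\ge6$. There are closed connected orientable surfaces $M$ of arbitrarily large genus and minimal immersions $f:M\to S^n$ with $\Ind(f)=n+1$. The same holds with $\Ind(f)=n+2$.
\end{theorem}

\noindent
This follows from Theorems \ref{seven} and \ref{eight} together with Proposition \ref{lambda}. The examples are full in a great $S^6$, and we do not claim that they are embedded. The conjectured inequality is now decided for every $n$ except $n=5$, which we leave open.

We join a very large number of Clifford tori and Veronese spheres by tiny connectors. Each connector adds a small indefinite quadratic term to the second variation. If the connectors are placed at random, the sum of these terms approaches a nonnegative form, which vanishes only when all the pieces move by a single vector field of $S^6$. The index is then that of an averaged form on vector fields, and a suitable distribution of the pieces makes it $7$.

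Averaging second variations is an idea of Simons and of Lawson and Simons \cite{Si,LS}. The passage from approximate to exact solutions follows the usual pattern of gluing constructions \cite{Kap}, and our use of randomness is modelled on the theorem of Alon and Roichman \cite{AR}.

\subsection{Plan of the paper}
Section 2 treats the averaged problem. The connector is constructed and analyzed in Section 3. In Section 4 we glue, and compute the index of the result. Section 5 concerns index $n+2$, nonorientable surfaces, and the case $n=5$.

\section{Minimal surfaces in $S^6$ and their averaged index form}

Write $\R^7=\R e_0\oplus\C^3$, with complex coordinate axes $P_1,P_2,P_3$, where $P_k$ has oriented basis $e_{2k-1},e_{2k}$. Put $\R^4=P_2\oplus P_3$. Let $\G=SO(7)$, with Haar probability measure and a bi-invariant metric. Let $\K=SO(2)\times SO(4)$ be the stabilizer of $e_0$ and of the oriented plane $P_1$.

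\subsection{Variation formulas}
For an immersed surface $x:M\to S^6$ with shape operator $\mathcal A$, and a normal field $V$, set
\[
Q(V)=\int_M|\nabla^\perp V|^2-|\mathcal A^V|^2-2|V|^2 .
\]
The associated Jacobi operator $\cL=\Delta^\perp+\tilde{\mathcal A}+2$ is the normal part of the linearization of the mean curvature $H=\operatorname{trace}\II$, whether or not $x$ is minimal.

Suppose $M$ is closed and minimal. Let $u$ be a field along $x$ tangent to $S^6$, and let $\varepsilon_u$ be the trace-free symmetric part of $\<du,dx\>$. The second variation formula for variations that need not be normal reads
\begin{equation}\label{energy}
Q(u^\perp)=\int_M|du|^2-2|u|^2-2|\varepsilon_u|^2,
\end{equation}
where $du$ is the derivative in $\R^7$ (compare \cite{EM}). In Euclidean space one omits the terms $-2|V|^2$ and $-2|u|^2$.

For a trace-free symmetric matrix $A$, let $u_A=Ax-\<Ax,x\>x$. Then $(\Delta+2)u_A$ has no normal part, and $\varepsilon_W=-\mathcal A^W$ for normal $W$. Polarizing \eqref{energy} gives
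\begin{equation}\label{proj}
Q(u_A^\perp,W)=2\int_M\<\II(A),W\>,
\end{equation}
where $\II(A)$ is the contraction of $\II$ with $A|_{TM}$.

Let $\mathfrak c$ be the $28$-dimensional space of conformal fields of $S^6$. It is spanned by the Killing fields, whose normal parts are in the kernel of $Q$, and the fields $e_k^\top=e_k-\<e_k,x\>x$, whose normal parts have eigenvalue $-2$.

\subsection{Weighted families of Clifford tori and Veronese spheres}
Let $\Sigma_1$ be the Clifford torus and $\Sigma_2$ the Veronese immersion of $S^2$, both regarded in $S^6$. They are homogeneous under subgroups $\mathsf H_1=T^2$ and $\mathsf H_2=SO(3)$ of $\G$. We position each with a base point at $e_0$ and tangent plane $P_1$ there. Given densities $\mu_1,\mu_2$ on $\G$, define
\[
\cQ(u)=\sum_{j=1,2}\int_\G\mu_j(g)\,Q_{g\Sigma_j}(u^\perp)\,dg .
\]
By \eqref{energy} this is a bounded form on the $H^1$ vector fields of $S^6$.

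\begin{proposition}\label{weights}
There are smooth $\mu_1,\mu_2$ of mean one, arbitrarily close to $1$, for which $\cQ$ has index $7$ and its kernel consists of the Killing fields. The same holds with index $8$.
\end{proposition}

\begin{proof}
First let $\mu_j\equiv1$, and call the form $\cQ_0$. Put $a_0=|\Sigma_1|+|\Sigma_2|$, and let $B_u$ be the trace-free symmetric part of $\nabla u$ on $S^6$. Averaging \eqref{energy} over all tangent planes and using Bochner's formula, we get
\[
\frac{\cQ_0(u)}{a_0}=\fint_{S^6}\tfrac13\big(|\nabla u|^2-5|u|^2\big)-\tfrac15|B_u|^2
=\fint_{S^6}\tfrac7{15}|B_u|^2-\tfrac29(\operatorname{div}u)^2 .
\]
The eigenvalues of $\cQ_0/a_0$ are therefore $\frac16(k-2)(k+7)$ on gradients of spherical harmonics of degree $k\ge1$, and $\frac7{30}(k-1)(k+6)$ on divergence-free eigenfields of degree $k\ge1$. So the $e_k^\top$ have eigenvalue $-\frac43$, the kernel is spanned by the Killing fields and the $u_A$, and all other eigenvalues are at least $\frac53$.

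We take $\mu_2=1+\delta\beta_2$ and $\mu_1=1+\delta^2\beta_1$, so that $\cQ=\cQ_0+\delta\cQ'+\delta^2\cQ''$. Killing fields lie in the kernel of all three forms.

\emph{The choice of $\beta_2$.} Let $\mathcal H_k$ denote the trace-free symmetric $k$-tensors. The tensor $T_0=\fint_{\Sigma_2}x^{\otimes3}$ lies in $\mathcal H_3(\R^7)$. It is nonzero, because the cube of the second Legendre polynomial has nonzero mean. For a linear function $\ell=\<E,x\>$, integration by parts on $\Sigma_2$ gives
\[
\int\<\II(\nabla\ell,\nabla\ell),E\>=\int\nabla^2\ell(\nabla\ell,\nabla\ell)+\ell|\nabla\ell|^2=2\int\ell^3 .
\]
By homogeneity, the value $\II_0$ of $\II$ at the base point thus satisfies $\<T_0,\II_0\>=2|T_0|^2\ne0$.

Let $T=\sum v^{\otimes3}\in\mathcal H_3(\R^7)$, summed over the vertices of a regular simplex inscribed in $S^6$, and put $\beta_2(g)=\<T,gT_0\>$. Let $T_x$ be the orthogonal projection of $T$ to $\mathcal H_3(x^\perp)$. All traces of $\II_0$ vanish. Under $SO(6)$ it is therefore the sum of an element of $\mathcal H_3(\R^6)$ and a trace-free tensor of mixed symmetry, and the second type does not occur in $\mathcal H_3(\R^7)=\bigoplus_{k\le3}\mathcal H_k(\R^6)$. By \eqref{proj} and Schur orthogonality on $SO(6)$,
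\[
\cQ'(u_A,w)=2|\Sigma_2|\int_\G\<T,gT_0\>\big\<(g\II_0)(A),w(ge_0)\big\>\,dg
=c_0\fint_{S^6}\<T_x(A),w\>
\]
with $c_0\neq0$. The field $T_x(A)$ is even in $x$, so it is orthogonal to $\ker\cQ_0$.

Now eliminate the orthogonal complement of $\ker\cQ_0$, on which $\cQ$ is nondegenerate of index $7$ for small $\delta$. The Schur complement on the fields $u_A$ is
\[
\delta^2\big(\mathcal S(A)+\cQ''(u_A)\big)+O(\delta^3),\qquad
\mathcal S(A)=-\frac{c_0^2}{a_0}\sum_{\lambda\ne0}\frac{\|T_x(A)_\lambda\|^2}{\lambda},
\]
where the subscript denotes the component in the $\lambda$-eigenspace of $\cQ_0/a_0$.

By Schur's lemma, $\fint T_x=\theta T$ with $\theta=\dim\mathcal H_3(\R^6)/\dim\mathcal H_3(\R^7)=\frac{50}{77}$. Summing over an orthonormal basis of matrices $A$, and using $\fint|e_k^\top|^2=\frac67$, we find
\[
\sum_A\|T_x(A)\|^2=\theta|T|^2,\qquad
\sum_A\|T_x(A)_{-4/3}\|^2=\tfrac76\theta^2|T|^2=\tfrac{25}{33}\,\theta|T|^2 .
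\]
Since $\frac34\cdot\frac{25}{33}>\frac35\cdot\frac8{33}$, the trace of $\mathcal S$ is positive.

\emph{The choice of $\beta_1$.} The quadratic forms in $A$ split into inequivalent irreducible $\G$-modules as $\R\oplus\mathcal H_2\oplus\mathcal H_4\oplus\mathcal W$, where $\mathcal W$ is the space of Weyl tensors. The form $\mathcal S$ is invariant under the symmetry group of the simplex, which is irreducible on $\R^7$, so $\mathcal S$ has no $\mathcal H_2$ component. Hence $\mathcal S\in c_1|A|^2+\mathcal H_4\oplus\mathcal W$ with $c_1>0$.

We claim that $\mathcal B(A)=Q_{\Sigma_1}(u_A^\perp)/|\Sigma_1|$ has nonzero components in both $\mathcal H_4$ and $\mathcal W$. Write the torus as $(\cos t,\sin t,\cos t',\sin t')/\sqrt2$ in an orthonormal basis $E_1,\dots,E_4$ of its span. The vectors $a=E_1+\ii E_3$ and $b=E_2+\ii E_4$ span an isotropic plane. For the symmetric products $A=aa,\,bb,\,ab$, the field $u_A^\perp$ is the unit normal in $S^3$ multiplied respectively by
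\[
\tfrac12+\tfrac14(\cos2t+\cos2t'),\quad \tfrac12-\tfrac14(\cos2t+\cos2t'),\quad\tfrac14(\sin2t+\sin2t').
\]
Here $\cL=\Delta+4$, and we obtain
\[
\mathcal B(aa,aa)=-\tfrac34,\qquad \mathcal B(aa,bb)-\mathcal B(ab,ab)=-\tfrac32 .
\]
These are pairings of $\mathcal B$ with elements of $\mathcal H_4\otimes\C$ and $\mathcal W\otimes\C$, which proves the claim.

By Schur orthogonality, a sum $\beta_1$ of matrix coefficients of these two modules can therefore make $\cQ''(u_A)$ any element of $\mathcal H_4\oplus\mathcal W$. For index $7$ we arrange $\mathcal S+\cQ''=c_1|A|^2$. For index $8$ we add a large multiple of $\re(A(a,a)^2)\in\mathcal H_4$, which has exactly one negative eigenvalue. Finally we take $\delta>0$ small.
\end{proof}

Until Section 5 we use weights of index $7$ with $\frac12\le\mu_j\le2$.

\subsection{Random frames}
A \emph{frame} of $\Sigma_j$ is a product $h=\eta k$ with $\eta\in\mathsf H_j$ and $k\in\K$. It sits at the image $p_h\in\Sigma_j$ of the base point under $\eta$. A \emph{random frame} $(j,h)$ is obtained by choosing $j\in\{1,2\}$, then $\eta$ and $k$, uniformly.

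\begin{lemma}\label{smooth}
Fix $j$ and a bounded function $\psi$ of the frame. On the isotypic component of $L^2(\G)$ belonging to an irreducible representation of dimension $D$, the operator $Sf(\gamma)=\EE_h\,\psi(h)f(\gamma h^{-1})$ has norm at most $CD^{-c}$, with $c>0$. In particular $S$ is compact.
\end{lemma}

\begin{proof}
The group generated by $\mathsf H_j$ and $\K$ contains the rotation group of every normal space of $\Sigma_j$. Any two of these $4$-planes in $\R^7$ share a line, and together they span $\R^7$ by \cite[Lemma 2.2]{KW}. So this group is $\G$. By Sard's theorem there is $t$ for which the analytic map $(\eta_0,k_1,\eta_1,\dots,k_t,\eta_t)\mapsto\eta_0k_1\eta_1\cdots k_t\eta_t$ has a regular point.

The image $\nu$ of Haar measure under this map has an $L^p$ density for some $p>1$; we recall the known argument (compare \cite{RS}). The set where the Jacobian lies in $[\epsilon,2\epsilon]$ has measure at most $C\epsilon^{c}$ by \L ojasiewicz's inequality. Covering it by balls of radius $c\epsilon$, we see that its image measure has density at most $C\epsilon^{-C}$. Now interpolate, and sum over dyadic $\epsilon$.

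By Young's inequality, a convolution power of $\nu$ lies in $L^2$. As $(S^*S)^t$ is convolution with a measure dominated by $C\nu$, a power of $S^*S$ is Hilbert--Schmidt. It commutes with left translations, so its eigenvalues on the given component have multiplicity at least $D$. The bound follows.
\end{proof}

\subsection{The coupling form}
We now let the surfaces $g\Sigma_j$ move independently. Let $\HH$ be the space of pairs $V=(V_1,V_2)$, where $V_j(g)$ is a normal field on $\Sigma_j$, with norm
\[
\|V\|^2=\sum_j\int_\G\mu_j(g)\|V_j(g)\|_{H^1}^2\,dg .
\]
A vector field $u$ defines the element $V_j(g)=g^{-1}(u\circ g)^\perp$, and $\cQ$ extends to $\HH$ as $\sum_j\int\mu_jQ_{\Sigma_j}(V_j(g))\,dg$. Let $\cP V\in\R^{28}$ list the $\mu$-weighted $L^2$ products of $V$ with the $e_k^\top$ and with a basis of Killing fields. Set
\[
Y(\gamma;j,h)=h^{-1}V_j(\gamma h^{-1})(p_h)\in\R^4,\qquad \bar Y(\gamma)=\EE_{j,h}Y(\gamma;j,h).
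\]
The map $V\mapsto\bar Y$ from $\HH$ to $L^2(\G;\R^4)$ is compact. Indeed, expand $V_j(g)$ in eigensections of $\Delta^\perp$. The tail is uniformly small in $L^2$, and Lemma \ref{smooth} applies to each remaining term.

Let $\tau\in\G$ exchange the first and third complex coordinates, let $\Pi$ be the projection to $P_2$, and define
\[
\cT(V)=\int_\G\EE_{j,h}\big|\Pi\big(Y(\gamma;j,h)-\bar Y(\gamma\tau)\big)\big|^2\,d\gamma .
\]

\begin{proposition}\label{limit}
There are $\kappa,c>0$ such that, for all $V\in\HH$,
\[
\cQ(V)+\kappa\cT(V)+\kappa|\cP V|^2\ge c\|V\|^2 .
\]
\end{proposition}

\begin{proof}
Suppose first that $\cT(V)=0$. Then, almost everywhere, $\phi(\gamma)=\<Y(\gamma;j,h),e_3\>$ is independent of $(j,h)$ and $\phi(\gamma\tau)=\phi(\gamma)$. Since $Y(\gamma k;j,hk)=k^{-1}Y(\gamma;j,h)$, we have
\begin{equation}\label{linear}
\phi(\gamma k)=\<Y(\gamma;j,h),ke_3\>,\qquad k\in\K .
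\end{equation}
So $\phi$ is right invariant under the rotations of $\<e_4,e_5,e_6\>$ and, conjugating by $\tau$, of $\<e_4,e_1,e_2\>$. These generate the stabilizer of $e_0$ and $e_3$. Thus $\phi$ is a function of the unit tangent vector $\gamma e_3$ at $\gamma e_0$.

By \eqref{linear}, $\phi$ is linear on almost every great $3$-sphere of almost every fibre $S^5$. The functions with this property form a closed $SO(6)$-invariant subspace of $L^2(S^5)$. That subspace contains $\re(x_1+\ii x_2)^k$ only for $k=1$, so it consists of the linear functions. Hence $V$ comes from an $L^2$ vector field $u$. The spectrum of $\cQ_0$ shows that $\|u\|_{H^1}\le C\|V\|$ for smooth fields, and mollifying on $\G$ gives $u\in H^1$. If also $\cP V=0$ and $V\neq0$, then $\cQ(V)>0$ by Proposition \ref{weights}.

If the proposition fails, there are unit vectors $V^k\rightharpoonup V$ with $\cT(V^k)\to0$, $\cP V^k\to0$ and $\limsup\cQ(V^k)\le0$. Then $\cT(V)=0$ and $\cT(V^k-V)\to0$. The form $\cT$ differs by a compact form from $\frac12\int\EE|Y|^2$, which is equivalent to the squared $L^2$ norm. So $V^k\to V$ in $L^2$. Since $\cQ-\|\cdot\|^2$ is $L^2$-continuous, $\cQ(V)\le0$, whence $V=0$. But then $\cQ(V^k)\to1$, a contradiction.
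\end{proof}

\section{A minimal surface with nine ends in $\R^6$}

From now on $m$ is a large integer, and
\[
L=\sqrt{2\pi m/\kappa},\qquad r=m^{-3},\qquad s=m^{-\log m},\qquad R=r/s .
\]
Positive constants $C,c$ do not depend on $m$, and $A\lesssim B$ means $A\le(\log m)^CB$. Note that $\log R\lesssim1$ and $m^C=s^{-o(1)}$.

\subsection{The Weierstrass data}
Choose signs $\varsigma=(\varsigma',\varsigma'')\in\{\pm1\}^2$. For $\alpha=1,\dots,4$ put
\begin{gather*}
(p_\alpha)=L(1,-1,\ii\sqrt3,-\ii\sqrt3),\qquad (a_\alpha)=(\varsigma',\varsigma',\varsigma'',-\varsigma''),\\
(d_\alpha)=(1,1,-1,-1),\qquad q_\alpha=p_\alpha+d_\alpha,\qquad b_\alpha=1 .
\end{gather*}
Let $\theta_\alpha=\sum'_\beta a_\beta(p_\alpha-p_\beta)^{-2}$, where $\sum'$ runs over whichever of the pairs $\{1,2\}$, $\{3,4\}$ does not contain $\alpha$. Define
\begin{gather*}
F_0=\sum_\alpha\frac{\theta_\alpha a_\alpha}{\zeta-p_\alpha},\qquad
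F_1=\sum_{\alpha\le2}\frac{a_\alpha}{\zeta-p_\alpha},\\
F_2=\sum_{\alpha\ge3}\frac{a_\alpha}{\zeta-p_\alpha},\qquad
F_3=\sum_\alpha\frac{b_\alpha}{\zeta-q_\alpha},
\end{gather*}
and
\begin{equation}\label{weier}
x(\zeta)=\big(\zeta+\overline{F_0},\ F_1+\overline{F_2},\ F_3\big)\in\C^3 .
\end{equation}
Since $(1\pm\ii\sqrt3)^3=-8$, the function $F_2''$ vanishes at $p_1,p_2$, and $F_1''$ vanishes at $p_3,p_4$. These are balancing conditions, similar to those of Traizet \cite{Tra}. They say that $F_1'F_2'$ has no residues, and comparing principal parts gives $\<x_\zeta,x_\zeta\>=F_0'+F_1'F_2'=0$. So \eqref{weier} is a conformal minimal immersion. We call this surface $\Gamma$.

It has nine planar ends, labelled by $l\in\{\infty,p_\alpha,q_\alpha\}$. For $z\in P_1$ with $|z|\ge CL$, the end $l$ is an oriented graph
\begin{equation}\label{end}
\sigma_lz+o_l+O(|z|^{-1}),\qquad\sigma_l\in SO(6),\quad o_l\perp\sigma_lP_1,\quad |o_l|\le CL,
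\end{equation}
with the corresponding bounds on derivatives. We may take $\sigma_l=\tau_l+O(L^{-2})$, where $\tau_l$ is independent of $L$ and $\varsigma$, with $\tau_\infty=1$ and $\tau_{q_\alpha}=\tau$. Let $\Gamma^R$ be $\Gamma$ with the parts $|z|>R$ of its ends removed.

Let $\varrho$ be a smoothing of $\min_\alpha|\zeta-p_\alpha|+\sum_\alpha(|\zeta-p_\alpha|^{-1}+|\zeta-q_\alpha|^{-1})$. In the metric $\varrho^{-2}|dx|^2$, the surface $\Gamma^R$ has bounded geometry and consists of five pieces of bounded size and thirteen cylinders of length $\lesssim1$. Also $|\nabla^k\II|\le C_k\varrho^{-1-k}$. We use the norm
\[
\|V\|_*^2=\int|dV|^2+\varrho^{-2}|V|^2 .
\]
On $\Gamma_\alpha=\{|\zeta-p_\alpha|\le\sqrt L\}$, put $w=\zeta-p_\alpha$. After an isometry of $\R^6$, the immersion there agrees with the twisted cubic
\begin{equation}\label{cubic}
w\longmapsto\big(w,\ a_\alpha/w,\ 1/(w-d_\alpha)\big)
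\end{equation}
up to an error whose $k$th derivatives in the induced metric are $O(L^{-2}\varrho^{1-k})$ for $k\ge1$. On the remaining part $\Gamma_0$ we have $|\II|\le CL^{-1}\varrho^{-1}$.

\subsection{Stability with fixed boundary}

\begin{lemma}\label{dirichlet}
If a normal field $W$ vanishes on $\partial\Gamma^R$, then $\|W\|_*^2\lesssim Q_{\Gamma^R}(W)$.
\end{lemma}

\begin{proof}
We begin with the cubic \eqref{cubic}. Its Gauss map extends to the Riemann sphere with degree $4$. So its normal bundle $\mathcal N$ and, by conformal invariance, its form $Q$ extend as well. For a complex curve, $Q(V)$ is a positive multiple of $\int|\bar\partial V|^2$ \cite[\S3.5]{Si}. By density this holds for all $H^1$ sections on the sphere.

A section of $\mathcal N^*(1)$ is a relation $\ell_1+\ell_2w^{-2}+\ell_3(w-d_\alpha)^{-2}=0$ with polynomials $\ell_k$ of degree at most one, so it vanishes. As $\deg\mathcal N=4$, we get $\mathcal N=\mathcal O(2)^{\oplus2}$. Thus an element of $\mathcal Z=\ker Q$ is determined by its values at $0,d_\alpha,\infty$.

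Let $B=\{|w|\le\sqrt L\}$, with the round metric. Write a section over $B$ as $V=Z+V^\circ$, where $Z\in\mathcal Z$ and $V^\circ$ is $L^2$-orthogonal to $\mathcal Z$ over the unit disc. For large $L$ we have $Q_B(V^\circ)\ge c\|V^\circ\|^2_{H^1(B)}$. Otherwise, extend normalized counterexamples to the sphere by reflection and take a weak limit. It has $Q\le0$ and is orthogonal to $\mathcal Z$, so it vanishes; by Rellich's theorem $Q_B(V^\circ)\to1$, a contradiction. The cap complementary to $B$ has area $O(L^{-1})$, so the same extension gives $|Q_B(Z,V')|\le CL^{-1/2}|Z|\,\|V'\|_{H^1(B)}$ for every $V'$. Hence
\begin{equation}\label{neumann}
Q_B(V)\ge c\|V-Z\|_{H^1(B)}^2-CL^{-1/2}|Z|^2 .
\end{equation}

Now extend $W$ by zero. Project it on $\Gamma_\alpha$ to a normal field $W_\alpha$ of the cubic; this changes $Q$ by $O(L^{-2})\|W\|_*^2$. By \eqref{neumann} there are $Z_\alpha\in\mathcal Z$ with
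\[
\Theta^2:=\int_{\Gamma_0}|dW|^2+\sum_\alpha\|W_\alpha-Z_\alpha\|^2_{H^1(B)}
\le C\big(Q(W)+CL^{-1/2}\|W\|_*^2\big).
\]
Integrate along the cylinders, using that $W$ vanishes far out on the end $\infty$. This gives $\|W\|_{*,\Gamma_0}\lesssim\Theta$ and $\|W_\alpha-Z_\alpha\|_{*,\Gamma_\alpha\cap\Gamma^R}\lesssim\Theta$. So the means of $Z_\alpha$ on the three boundary circles of $\Gamma_\alpha\cap\Gamma^R$ are $\lesssim\Theta$. They differ from its values at $0,d_\alpha,\infty$ by $O(L^{-1/2})|Z_\alpha|$, whence $|Z_\alpha|\lesssim\Theta$. Therefore $\|W\|_*\lesssim\Theta$, and the term with $L^{-1/2}$ can be absorbed.
\end{proof}

\subsection{Translating the ends}
Let $y=(y_l)\in(\R^4)^9$. Put $\xi_\alpha=\Pi(y_{q_\alpha}-y_\infty)\in P_2=\C$, and let $\omega_\alpha$ be the first complex coordinate of $\tau_{q_\alpha}y_{q_\alpha}-\tau_{p_\alpha}y_{p_\alpha}$. Define a quadratic form, independent of $L$, by
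\begin{equation}\label{spring}
\mathsf E(y)=-8\pi\re\sum_{\alpha\le2<\beta}\frac{L^2}{(p_\alpha-p_\beta)^2}\,
(\xi_\alpha+a_\alpha\omega_\alpha)(\bar\xi_\beta+a_\beta\omega_\beta).
\end{equation}
Each of the four coefficients $L^2(p_\alpha-p_\beta)^{-2}$ has real part $-\frac18$.

\begin{lemma}\label{translate}
There is a normal field $Z_y$ on $\Gamma$, linear in $y$, such that for $|y|\le1$:
\begin{enumerate}
\item $|Z_y|+\varrho|dZ_y|\le C$, and $|Z_y-\sigma_ly_l|+|z||dZ_y|\le C/|z|$ on the graph \eqref{end};
\item $|Q(Z_y,W)|\le CL^{-2}\|W\|_*$ for compactly supported $W$;
\item $Q(Z_y)=L^{-2}\mathsf E(y)+O(L^{-3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{weier} vary $a_\alpha,b_\alpha,p_\alpha,q_\alpha$ with bounded complex velocities, keeping the $\theta_\alpha$ fixed, and translate with velocity $(0,t_2,t_3)$. This gives a harmonic field $\dot x$ depending on $18$ complex parameters. Write $\dot x=Z+\nu x_\zeta+\bar\nu x_{\bar\zeta}$ with $Z$ normal.

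Near $p_\alpha$ put $\nu_0=-\dot p_\alpha-(\dot a_\alpha/a_\alpha)w$. Then $\dot x-2\re(\nu_0x_\zeta)$ is smooth. So $Z$ extends smoothly over $p_\alpha$, and $\nu=\nu_0+O(|w|^2)$. The analogous statement holds at $q_\alpha$. Up to $O(L^{-1})$, the limits of $Z$ at $\infty$, $p_\alpha$, $q_\alpha$ are
\[
(0,t_2,t_3),\quad
(\dot p_\alpha,\,0,\,t_3-d_\alpha\dot b_\alpha+\dot d_\alpha),\quad
(\dot q_\alpha,\,t_2+[d_\alpha\dot a_\alpha-a_\alpha\dot d_\alpha],\,0),
\]
where $\dot d_\alpha=\dot q_\alpha-\dot p_\alpha$ and the bracket is conjugated if $\alpha\ge3$. This triangular system has a bounded inverse. We can therefore prescribe the limits $\sigma_ly_l$, and (1) follows. Moreover, up to $O(L^{-1})$,
\begin{equation}\label{adot}
\dot a_\alpha=\xi_\alpha+a_\alpha\omega_\alpha\quad(\alpha\le2),\qquad
\dot a_\beta=-(\bar\xi_\beta+a_\beta\omega_\beta)\quad(\beta\ge3).
\end{equation}

The function $\Psi=\<\dot x_\zeta,x_\zeta\>$ is half the variation of $F_0'+F_1'F_2'$. It is rational, is $O(\zeta^{-2})$ at infinity, and has poles only at the $p_\alpha$. For $\alpha\le2$, the singular terms of $F_0'+F_1'F_2'$ are $-a_\alpha(\zeta-p_\alpha)^{-2}(\theta_\alpha+F_2')$, and initially $\theta_\alpha+F_2'=O(L^{-4}w^2)$. The case $\alpha\ge3$ is symmetric. So the principal part of $2\Psi$ at $p_\alpha$ is
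\begin{equation}\label{pp}
\frac{a_\alpha}{w^2}\Big({\sum_\beta}'\frac{\dot a_\beta}{(p_\alpha-p_\beta)^2}+O(L^{-3})\Big)+\frac{O(L^{-3})}{w}.
\end{equation}
Put $\lambda=|x_\zeta|^2$. Since $\lambda\ge c(1+\sum|\zeta-p_\alpha|^{-4})$, we obtain
\[
\|\varepsilon_{\dot x}\|_{L^2}^2=4\int\lambda^{-1}|\Psi|^2\,d^2\zeta\le CL^{-4}.
\]
As $\dot x$ is harmonic, the Euclidean form of \eqref{energy} gives $Q(Z,W)=2\int\<\varepsilon_{\dot x},\mathcal A^W\>$. This proves (2).

By (1), the last identity also holds for $W=Z$. We have $\Psi=-\<Z,x_{\zeta\zeta}\>+\lambda\bar\nu_\zeta$. Hence, by Stokes' theorem,
\begin{align*}
Q(Z)&=8\re\int\lambda^{-1}\Psi\,\<Z,x_{\bar\zeta\bar\zeta}\>\,d^2\zeta
=8\re\int\big(\Psi\nu_{\bar\zeta}-\lambda^{-1}|\Psi|^2\big)\,d^2\zeta\\
&=8\pi\re\sum_\alpha\operatorname*{Res}_{p_\alpha}\Big(\dot p_\alpha+\frac{\dot a_\alpha}{a_\alpha}w\Big)\Psi+O(L^{-4}).
\end{align*}
By \eqref{pp} this equals $8\pi\re\sum_{\alpha\le2<\beta}\dot a_\alpha\dot a_\beta(p_\alpha-p_\beta)^{-2}+O(L^{-3})$, and \eqref{adot} gives (3).
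\end{proof}

\section{Minimal surfaces of index $n+1$ in $S^n$}

\subsection{The approximate surface}
Let $N=\lceil s^{-42}\rceil$. For large $k$, a connected Ahlfors regular space of dimension $d$ and finite measure can be divided into $k$ sets of equal measure and diameter $O(k^{-1/d})$ \cite{GL}. Since $\dim\G=21$, we get three partitions of $\G$ into cells of diameter $O(s^2)$. The first has cells $D_1,\dots,D_N$ of Haar measure $1/N$. For $j=1,2$ there is another, with $2N$ cells $C_i$, $i\in I_j$, satisfying $\int_{C_i}\mu_j=1/(2N)$. Choose $\gamma_w\in D_w$ and $g_i\in C_i$. The $4N$ surfaces $g_i\Sigma_j$, indexed by $I=I_1\sqcup I_2$, are the \emph{sheets}.

Let $\Phi(v)=\sqrt{1-|v|^2}\,e_0+v$ for small $v\in\C^3$. Let $\hat\sigma_l\in\G$ be $\sigma_l$ followed by the rotation in the plane of $e_0$ and $o_l$ which takes $e_0$ to $\Phi(so_l)$.

A \emph{round} consists of the following random choices. First choose $\varsigma$ uniformly. Then, independently for each end $l$, choose a random frame $(j_l,h_l)$ and an injection $\iota_l:\{1,\dots,N\}\to I_{j_l}$ whose conditional law satisfies
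\begin{equation}\label{law}
\operatorname{Prob}\big(\iota_l(w)=i\big)=N\,\big|D_w\hat\sigma_lh_l^{-1}\cap C_i\big| .
\end{equation}
Such a law exists by Birkhoff's theorem, because this matrix has row sums $1$ and column sums at most $1$. We perform $m$ independent rounds.

Near $p_h$ use the coordinate $z=\operatorname{pr}_{P_1}h^{-1}x$, and let $B_h=\{|z|<r\}\subset\Sigma_j$. With probability $1-O(m^{-2})$, the $9m$ chosen points $p_h$ are at least $m^{-2}$ apart in $\Sigma_1\sqcup\Sigma_2$. We keep only such outcomes, so the discs are disjoint.

Fix a round and an index $w$. For $i=\iota_l(w)$ we have $g_ih_l=\gamma_w\hat\sigma_l+O(s^2)$. So in the chart $\gamma_w\Phi$, the disc $g_iB_{h_l}$ is parametrized by $\sigma_lz+so_l+O(s^2+|z|^2)$. By \eqref{end}, the end $l$ of $s\Gamma$ is parametrized by $\sigma_lz+so_l+O(s^2/|z|)$. Remove the nine discs and insert $s\Gamma^R$, passing from its parametrization to that of each disc by a cutoff on $s^{2/3}\le|z|\le2s^{2/3}$. We call the inserted piece $\cU$ a \emph{connector}.

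Doing this for all rounds and all $w$ produces a closed immersed surface $M$. It is oriented, since every coordinate $z$ is positively oriented, and
\begin{equation}\label{euler}
\chi(M)=2N\chi(\Sigma_2)-16mN .
\end{equation}

Let $\rho$ equal $s\varrho$ on the connectors, and extend it smoothly so as to be comparable to $r$ elsewhere. Then $\rho\ge cs$. Let $\|\cdot\|_{(k)}$ be the $C^{k,1/2}$ norm in the metric $\rho^{-2}|dx|^2$, which has bounded geometry. On $M$ we define $\|\cdot\|_*$ using $\rho$. The two parametrizations differ by $O(s^{4/3})$ on the cutoff annuli. Inside these annuli, the spherical metric differs from the Euclidean one by $O(|v|^2)$ with $|v|\le Cs^{2/3}$. Outside them $M$ is minimal. Hence
\begin{equation}\label{error}
\|\rho^2H\|_{(0)}\le Cs^{4/3}.
\end{equation}

The boundary data of a normal field $V$ on $\cU$ are the functions $\varphi_l=\operatorname{pr}_{\R^4}(g_ih_l)^{-1}V$ on the nine circles $|z|=r$. Let $y_l$ be the mean of $\varphi_l$, let $\cD(\varphi_l)$ be the Dirichlet integral of its harmonic extension to the disc, and put $\|\varphi\|^2=\sum_l(|y_l|^2+\cD(\varphi_l))$.

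\begin{lemma}\label{dtn}
Normal fields $W$ vanishing on $\partial\cU$ satisfy $\|W\|_*^2\lesssim Q_\cU(W)$. The minimizer $E\varphi$ of $Q_\cU$ with boundary data $\varphi$ satisfies $\|E\varphi\|_*\lesssim\|\varphi\|$ and
\[
\Big|Q_\cU(E\varphi)-\sum_l\cD(\varphi_l)-L^{-2}\mathsf E(y)\Big|\lesssim L^{-3}\|\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
After rescaling by $1/s$ and rotating by $\gamma_w^{-1}$, the $k$th derivatives of the immersions of $\cU$ and $\Gamma^R$ differ by $O(r\varrho^{1-k})$ for $k\ge1$. Identify their normal bundles by projection. This changes $Q$ by $O(r)\|\cdot\|_*^2$ and boundary data by $O(r)\|\varphi\|$. Since $r=O(L^{-6})$, the first claim follows from Lemma \ref{dirichlet}.

Let $\|\varphi\|=1$. Extend $\varphi_l-y_l$ harmonically to the disc $|z|\le R$, and cut it off to zero between the radii $2\sqrt R$ and $\sqrt R$, where it is $O(R^{-1/2})$. Regard the result as a normal field $G_l$ on the end $l$. On its support the end is flat up to $O(R^{-1})$, and $\|dZ_y\|_{L^2}=O(R^{-1/2})$. So for $V=Z_y+\sum G_l$, Lemma \ref{translate} gives $\|V\|_*\lesssim1$ and
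\[
\Big|Q_\cU(V)-\sum\cD(\varphi_l)-L^{-2}\mathsf E(y)\Big|\lesssim L^{-3},\qquad
|Q_\cU(V,W)|\lesssim L^{-2}\|W\|_*
\]
for $W$ vanishing on the boundary. The data of $V$ are $\varphi+O(r)$. Inverting this linear map, we may take them to be $\varphi$, with the same estimates. By the first claim, passing from $V$ to the minimizer changes $V$ by $\lesssim L^{-2}$ and $Q$ by $\lesssim L^{-4}$.
\end{proof}

\subsection{The choice of the rounds}
Let $\HH_N\subset\HH$ consist of the elements which are constant on each cell $C_i$. These are the families $(V_i)_{i\in I}$ of normal fields on the sheets, with
\[
\|V\|^2=\frac1{2N}\sum_i\|V_i\|^2_{H^1},\qquad\cQ(V)=\frac1{2N}\sum_iQ(V_i).
\]
Such a family has boundary data at every connector. The trace inequality on a circle of radius $r$ gives
\begin{equation}\label{trace}
|y_l|^2+\cD(\varphi_l)\le C\log m\,\|V_{\iota_l(w)}\|_{H^1}^2 .
\end{equation}
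For a round $e$, put $\cT_e(V)=\frac1{4\pi N}\sum_w\mathsf E(y)$, summed over its connectors. For $i,i'\in I$, let $m\mathsf A_{ii'}$ be the number of quadruples $(e,w,l,l')$ with $l\ne l'$, $\iota_l(w)=i$ and $\iota_{l'}(w)=i'$. The symmetric matrix $\mathsf A$ has row sums at most $72$. We write $\|\cdot\|_p$ for the $\ell^p$ norms of the uniform probability measure on $I$.

\begin{lemma}\label{random}
With probability tending to one,
\begin{enumerate}
\item $\frac1m\sum_e\cT_e(V)=\cT(V)+o(1)\|V\|^2$, uniformly on $\HH_N$;
\item $\mathsf A=\mathsf A'+\mathsf A''$, where $\|\mathsf A'v\|_\infty\le m^C\|v\|_2$ and $\|\mathsf A''v\|_2\le m^{-c}\|v\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For symmetric $d\times d$ matrices $X_1,\dots,X_m$ of norm at most $b$ and independent random signs, $\EE\|\sum\pm X_e\|\le b\sqrt{2m\log 2d}$ \cite[Theorem 4.1.1]{Tr}. Now let the $X_e$ be independent, identically distributed self-adjoint operators of norm at most $b$ and rank at most $CN$. Symmetrizing, and applying this bound on the span of their ranges, we get
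\[
\EE\Big\|\frac1m\sum X_e-\EE X_1\Big\|\lesssim b\,m^{-1/2}.
\]
By \eqref{trace} and the injectivity of the $\iota_l$, this applies with $b\lesssim1$ to the $\cT_e$ and to the contributions of the rounds to $m\mathsf A$. So it suffices to prove (1) and (2) for the expectations.

For (1), note that the point with a given coordinate $z$ in a random frame is uniformly distributed on $\Sigma_j$. Integrating along rays, we see that $h^{-1}V_i(p_h)$ differs from the corresponding mean over $\partial B_h$ by $O(r)\|V_i\|_{H^1}$ in quadratic mean. So we may replace the $y_l$ by these point values. By \eqref{law}, for given $\varsigma$ and $w$ they are then independent, and $y_l$ has the law of $Y(\gamma\hat\sigma_l;j,h)$ with $\gamma$ uniform in $D_w$.

After summing over $w$, the terms of $\mathsf E$ involving a single end become integrals over $\G$, which are unchanged when $\hat\sigma_l$ is replaced by $\tau_l$. The terms involving two ends depend only on the cell averages of the functions $\bar Y(\,\cdot\,\hat\sigma_l)$. Since $V\mapsto\bar Y$ is compact, these converge in $L^2$ to $\bar Y(\,\cdot\,\tau_l)$, uniformly for $\|V\|\le1$. Therefore
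\[
\EE\cT_e(V)=\frac1{4\pi}\int_\G\EE\,\mathsf E\big((Y(\gamma\tau_l;j_l,h_l))_l\big)\,d\gamma+o(1)\|V\|^2 .
\]
Averaging over $\varsigma$ removes all terms of \eqref{spring} containing an $\omega_\alpha$. The frames are independent and all $\tau_{q_\alpha}$ equal $\tau$, so for $\alpha\ne\beta$
\[
\EE\,\xi_\alpha\bar\xi_\beta=\EE_{j,h}\big|\Pi\big(\bar Y(\gamma\tau)-Y(\gamma;j,h)\big)\big|^2 .
\]
As $-8\pi\cdot4\cdot(-\frac18)=4\pi$, this proves (1).

For (2), regard $v\in\R^I$ as a pair of step functions $v_j$ on $\G$, and put $\bar v(\gamma)=\EE_{j,h}v_j(\gamma h^{-1})$. Then
\[
\sum_{i,i'}v'_i\,(\EE\mathsf A_{ii'})\,v_{i'}
=\EE_\varsigma\sum_{l\ne l'}\sum_w\fint_{D_w\hat\sigma_l}\bar v'\fint_{D_w\hat\sigma_{l'}}\bar v .
\]
Split $\bar v$ into its components in representations of dimension at most $m$, and the rest. By Weyl's dimension formula there are at most $m^3$ such representations, so the first part is bounded pointwise by $m^C\|v\|_2$. The rest has $L^2$ norm at most $m^{-c}\|v\|_2$ by Lemma \ref{smooth}. Pairing the two parts with $v'$ in $\ell^1$ and in $\ell^2$ respectively gives (2).
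\end{proof}

We fix an outcome with these properties.

\subsection{The index estimate}
Let $V$ be a normal field on $M$. Restrict it to the perforated sheets, and extend its $\R^4$ coordinates harmonically over the removed discs. This defines $\tilde V\in\HH_N$. Write $V=V^0+W$, where $V^0=V$ outside the connectors and $V^0=E\varphi$ on them. Then $Q(V^0,W)=0$.

On a removed disc, $Q(\tilde V_i)=\cD(\varphi_l)+O(r)\|\varphi\|^2$. By \eqref{trace}, $\frac1N\sum_\cU\|\varphi\|^2\lesssim m\|\tilde V\|^2$. Recall that $2\pi m/L^2=\kappa$. Summing Lemma \ref{dtn} over the connectors and using Lemma \ref{random}(1), we obtain
\begin{equation}\label{split}
\tfrac1{2N}Q(V)=\cQ(\tilde V)+\kappa\cT(\tilde V)+o(1)\|\tilde V\|^2+\tfrac1{2N}Q(W).
\end{equation}
Put $\|V\|_M^2=\frac1{2N}\|V\|_*^2$. Let $\cP_MV\in\R^{28}$ list the integrals $\frac1{2N}\int_M\<V,X\>$ for our basis of $\mathfrak c$.

\begin{proposition}\label{coercive}
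If $\cP_MV=0$, then $\frac1{2N}Q(V)\ge m^{-C}\|V\|_M^2$.
\end{proposition}

\begin{proof}
The cells have diameter $O(s^2)$, and $\int_\cU|V|\le Cr^2\|V\|_{*,\cU}$, with a similar bound on the discs. Hence
\[
|\cP\tilde V-\cP_MV|\lesssim mr^2\big(\|\tilde V\|+\|W\|_M\big).
\]
Now \eqref{split}, Proposition \ref{limit} and Lemma \ref{dtn} give $\|\tilde V\|^2+\|W\|_M^2\lesssim\frac1{2N}Q(V)$. Finally, $\|V\|_M\le m^C\|\tilde V\|+\|W\|_M$.
\end{proof}

\subsection{A pointwise estimate for the Jacobi operator}
A direct passage from Proposition \ref{coercive} to pointwise bounds would lose a factor $\sqrt N$, which is too much. The mixing property in Lemma \ref{random}(2) avoids this loss.

\begin{proposition}\label{inverse}
For each $C^{0,1/2}$ normal field $F$ and each $b\in\R^{28}$, there is a unique pair $(V,X)$ with $X\in\mathfrak c$ such that $\cL V-X^\perp=F$ and $\cP_MV=b$. It satisfies
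\[
\|V\|_{(2)}+|X|\le s^{-o(1)}\big(\|\rho^2F\|_{(0)}+|b|\big).
\]
\end{proposition}

\begin{proof}
For $X\in\mathfrak c$ we have $\|X^\perp\|_{(2)}\le C|X|$ and $\frac1{2N}\int_M|X^\perp|^2\ge c|X|^2$. Subtracting such a field from $V$, we may assume $b=0$ and $\|\rho^2F\|_{(0)}\le1$. Proposition \ref{coercive} gives existence and uniqueness. Since $\frac1N\int_M\rho^{-2}\le m^C$, it also gives $\|V\|_M\le m^C$. Testing the equation with $X^\perp$ then gives $|X|\le m^C$.

Put $v_i=\|\tilde V_i\|_{H^1}$, so that $\|v\|_2\le m^C$. Let $V^i$ equal $V$ on the $i$th perforated sheet, vanish on the others, and minimize $Q$ on the connectors. Then $V^0=\sum_iV^i$. We have $|\cP\tilde V^i|\le Cv_i/N$, so \eqref{split} and Proposition \ref{limit} yield $Q(V^i)\ge cv_i^2$. For $i'\ne i$, polarizing Lemma \ref{dtn} and using \eqref{trace} gives $|Q(V^i,V^{i'})|\lesssim\mathsf A_{ii'}v_iv_{i'}$. The equation gives $|Q(V,V^i)|\le m^Cv_i$. Together these show that, componentwise,
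\begin{equation}\label{sub}
v\le(\log m)^C\mathsf Av+m^C .
\end{equation}

Choose $t\le C\log m$ with $m^{-ct}\sqrt{4N}\le1$. From
\[
\mathsf A^t=\sum_{k=0}^{t-1}\mathsf A^k\mathsf A'(\mathsf A'')^{t-1-k}+(\mathsf A'')^t
\]
we get $\|\mathsf A^tv\|_\infty\le72^tm^C$. Iterating \eqref{sub} $t$ times, we find
\[
\|v\|_\infty\le\exp(C\log m\log\log m)=s^{-o(1)}.
\]
On each connector, Lemma \ref{dtn} and the equation give $\|W\|_*\le m^C$, and hence $\|V\|_*\le s^{-o(1)}$. So in the metric $\rho^{-2}|dx|^2$, the $L^2$ norm of $V$ on every unit ball is at most $s^{-o(1)}$. Interior elliptic estimates finish the proof.
\end{proof}

\subsection{The exact solution}

\begin{theorem}\label{seven}
For all large $m$, the surface $M$ is connected and admits a full minimal immersion $f:M\to S^6$ with index $7$ and nullity $21$. Its genus tends to infinity with $m$.
\end{theorem}

\begin{proof}
Let $x_V=(x+V)/|x+V|$, with mean curvature $H_V$. For $X\in\mathfrak c$, let $X_V^\perp$ be the normal part of $X$ along $x_V$. Define $\mathcal F(V,X)$ to have three components: the projection of $H_V-X_V^\perp$ to the normal bundle of $x$, the vector $\frac1{2N}\int x_V\,dA_V$, and the Killing entries of $\cP_MV$. We use the norms of Proposition \ref{inverse}.

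By \eqref{error} and $\Delta x=H-2x$, we have $\|\mathcal F(0)\|\le m^Cs^{4/3}$. The derivative $D\mathcal F(0)$ is the operator of Proposition \ref{inverse}, up to the term $-\frac1{2N}\int x\<H,V\>$, whose norm is at most $m^Cs^{4/3}$. Rescaling by $\rho\ge cs$ shows that $\|D^2\mathcal F\|\le m^C/s$ on the ball of radius $s^{5/4}$. The contraction principle therefore gives a zero $(V,X)$ of $\mathcal F$ in this ball.

Put $f=x_V$. It is a smooth immersion with $H_V=X_V^\perp$ and $\int f\,dA_V=0$. Write $X$ as $E^\top$ plus a Killing field. The first variation formula gives
\[
\int|H_V|^2=\int\<H_V,X\>=2\int\<E,f\>=0,
\]
so $f$ is minimal.

Identifying the normal bundles of $x$ and $f$ by projection changes $Q$ by $O(s^{1/4})\|\cdot\|_*^2$. By Proposition \ref{coercive}, the index form of $f$ is positive on a subspace of codimension $28$. So the index and nullity add up to at most $28$. The normal parts of the Killing fields remain independent, so the nullity is at least $21$. Each component of $M$ contains a perforated sheet, on which $f$ is $C^2$-close to $x$. It is therefore not totally geodesic, and has index at least $7$. Hence $M$ is connected, the index is $7$, and the nullity is $21$.

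The image of $f$ comes within $o(1)$ of every point of $S^6$, so $f$ is full. The genus tends to infinity by \eqref{euler}.
\end{proof}

\subsection{The first eigenvalue and higher codimension}

\begin{proposition}\label{lambda}
If the $\mu_j$ are close enough to $1$, the rounds can be chosen so that the first nonzero Laplace eigenvalue of $f$ is $2$. The index of $f$ in $S^n\supset S^6$ is then $\Ind(f)+n-6$.
\end{proposition}

\begin{proof}
We repeat the index estimate for the form $Q^0(u)=\int|du|^2-2u^2$ on functions. Define $\cQ^0$ and $\cT^0$ as in Section 2, with $Y=u_j(\gamma h^{-1})(p_h)$ and without $\Pi$. An element of $\ker\cT^0$ is a function on $\G$ invariant under $\K$ and $\tau$, hence a function on $S^6$. On such functions, when $\mu_j\equiv1$,
\[
\cQ^0(u)=a_0\fint_{S^6}\tfrac13|\nabla u|^2-2u^2 .
\]
This is coercive on the spherical harmonics of degree at least $2$, and it stays so for $\mu_j$ near $1$. The proof of Proposition \ref{limit} now gives $\kappa_0$ such that $\cQ^0+\kappa_0\cT^0$ is coercive on a subspace of codimension $8$.

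Let $u$ be a function on a connector. Each end contains a long, nearly flat annulus, so Fourier series give $\int_\cU|du|^2\ge(1-o(1))\sum\cD(\varphi_l)$. Integration along the cylinders gives
\[
|y_\infty-y_{q_1}|^2\lesssim\int_\cU|du|^2,\qquad\|u\|_*^2\lesssim\int_\cU|du|^2+|y|^2 .
\]
Also $\int_\cU u^2\le Cr^2\|u\|_*^2$. Spending a fraction $m^{-1/2}$ of the energy on the two displayed bounds, we get
\[
Q^0_\cU(u)\ge(1-o(1))\sum_l\cD(\varphi_l)+\frac{2\kappa_0}m|y_\infty-y_{q_1}|^2+\frac{\|u\|_*^2}{m^2}-\frac{|y|^2}{m^{3/2}} .
\]
By the proof of Lemma \ref{random}(1) and Jensen's inequality, with probability tending to one the average of $|y_\infty-y_{q_1}|^2$ over all connectors is at least $\cT^0(\tilde u)-o(1)\|\tilde u\|^2$ for every $u$. We require this of the rounds as well.

Summing as in \eqref{split}, we obtain $\frac1{2N}Q^0(u)\ge m^{-C}\|u\|_M^2$ on a subspace of codimension at most $8$. This persists for $f$. So $f$ has at most $8$ Laplace eigenvalues in $[0,2]$, and the constants and the seven coordinates account for all of them.

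Each of the $n-6$ additional parallel normal directions in $S^n$ has index form $Q^0$, and so adds exactly one to the index (as in \cite[Proposition 3.13]{Kar}).
\end{proof}

\section{Remarks on the equality case and the remaining cases}

\subsection{The case of index $n+2$}

\begin{theorem}\label{eight}
Theorem \ref{seven} and Proposition \ref{lambda} also hold with index $8$ in place of $7$.
\end{theorem}

\begin{proof}
Use the weights of index $8$ from Proposition \ref{weights}. Choose a smooth field $u_*$ with $\cP u_*=0$ and $\cQ(u_*)<0$. Proposition \ref{limit} holds, with the same proof, after adding $\kappa\,\cQ(u_*,V)^2$ on the left. So the estimate of Proposition \ref{coercive} holds on a hyperplane of $\ker\cP_M$. The bound $Q(V^i)\ge cv_i^2$ is unchanged, since $|\cQ(u_*,\tilde V^i)|\le Cv_i/N$.

For $u\in\mathfrak c\oplus\R u_*$, let $V_u$ equal $u^\perp$ on the perforated sheets and minimize $Q$ on the connectors. Then $\tilde V_u\to u$ in $\HH$ and $\cT(u)=0$. Hence $\frac1{2N}Q(V_u)\to\cQ(u)$ by \eqref{split}, while $\cP_MV_u\to\cP u$ and $\|V_u\|_M\le m^C|u|$. So $\ker\cP_M$ contains a nonzero field with $\frac1{2N}Q\le-m^{-C}\|\cdot\|_M^2$. By the min-max principle, the form $\frac1{2N}Q$ on $\ker\cP_M$ has an inverse of norm at most $m^C$.

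The proof of Proposition \ref{inverse} and the construction of $f$ used Proposition \ref{coercive} only through this bound. The index and nullity of $f$ now add up to at most $29$. The nullity is at least $21$, and the fields $V_u$ with $u$ in the span of $u_*$ and the $e_k^\top$ show that the index is at least $8$. So the index is $8$. The surface is connected, since two components would give index at least $14$. The proof of Proposition \ref{lambda} needs no change.
\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{On nonorientable minimal surfaces}
The orientability of $\Sigma_2$ was used only to orient $M$. Taking the Veronese projective plane for $\Sigma_2$, the same proofs give the following.

\begin{theorem}
For every $n\ge6$ there are closed connected nonorientable immersed minimal surfaces in $S^n$ with index $n+1$ and arbitrarily negative Euler characteristic.
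\end{theorem}

Thus the index characterization of the Veronese surface in \cite{CLW} does not extend to immersed surfaces in $S^n$ for $n\ge6$.

\subsection{On the five-sphere}
Our connector needs six dimensions. In dimension four the relevant neck is the conic $z_1z_2=a$, whose parameter $a$ can change while the asymptotic planes stay fixed. The third coordinate of the twisted cubic ties $a$ to the positions of the ends, and Lemma \ref{dirichlet} depends on this. By Micallef's theorem \cite{Mi}, a complete stable oriented minimal surface of genus zero and finite total curvature is holomorphic in an even-dimensional affine subspace. So $\R^5$ offers no direct substitute for the cubic, and we do not know whether the conjecture of Kusner and Wang holds in $S^5$.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AR} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994), 271--284.
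\bibitem{BK} J. Bernstein and D. Ketover, \emph{Orientable minimal submanifolds of low index in the sphere}, arXiv:2609.23873.
\bibitem{CLW} A. Carlotto, Y. Li and Z. Wang, \emph{Morse index characterization of the Veronese projective plane}, arXiv:2610.35820.
\bibitem{Ej} N. Ejiri, \emph{The index of minimal immersions of $S^2$ into $S^{2n}$}, Math. Z. 184 (1983), 127--132.
\bibitem{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008), 223--239.
\bibitem{GL} G. Gigante and P. Leopardi, \emph{Diameter bounded equal measure partitions of Ahlfors regular metric measure spaces}, Discrete Comput. Geom. 57 (2017), 419--430.
\bibitem{Kap} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990), 239--330.
\bibitem{Kar} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. 223 (2021), 335--377.
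\bibitem{KW} R. Kusner and P. Wang, \emph{On the index of minimal $2$-tori in the $4$-sphere}, arXiv:1803.01615.
\bibitem{LS} H. B. Lawson and J. Simons, \emph{On stable currents and their application to global problems in real and complex geometry}, Ann. of Math. 98 (1973), 427--450.
\bibitem{Mi} M. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984), 57--84.
\bibitem{RS} F. Ricci and E. M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals II}, J. Funct. Anal. 78 (1988), 56--84.
\bibitem{Si} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.
\bibitem{Tra} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. 60 (2002), 103--153.
\bibitem{Tr} J. A. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015), 1--230.
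\bibitem{Ur} F. Urbano, \emph{Minimal surfaces with low index in the three-dimensional sphere}, Proc. Amer. Math. Soc. 108 (1990), 989--992.
\end{thebibliography}
}
\end{document}
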